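\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newtheorem{prior}{Theorem}
\renewcommand{\theprior}{\Alph{prior}}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}

\title{On logarithmic bounds for well spaced tubes in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider $\delta$-tubes $T$ of unit length in $\R^n$, $n\ge2$, whose axes are $\sqrt\delta$-separated in the space of lines. We prove that
\[
\int\Bigl(\sum_T\one_T\Bigr)^{\frac n{n-1}}\lesssim\log\frac1\delta\cdot\sum_T|T|.
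\]
This is the inequality of the Kakeya maximal conjecture, with separation of directions replaced by separation of lines. A refinement gives a Szemer\'edi--Trotter bound for separated points, sharp up to one logarithm in every dimension. We deduce polylogarithmic $L^n$ bounds for maximal averages and maximal singular integrals along $N$ arbitrary directions in a cap of radius $N^{-1/2}$, on average over the position of the cap. The earlier estimates for well spaced tubes, due to Guth, Solomon and Wang, cover $n\le3$. The proof applies subharmonicity to a Gram determinant of Gaussians.
\end{abstract}

\maketitle

\section{Introduction}

Write $n=d+1\ge2$. A slope $v\in\R^d$ determines the direction $e_v=(1,v)\in\R^n$. For a finite set of slopes $V$, put
\[
M_vf(x)=\sup_{r>0}\frac1{2r}\int_{-r}^r|f(x-te_v)|\,dt,\qquad M_Vf=\max_{v\in V}M_vf.
\]
In the plane, the norm of this operator grows logarithmically.

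\begin{prior}[Katz \cite{Katz}]
If $n=2$ and $\#V\le N$, then $\|M_V\|_{L^2\to L^2}\lesssim\log N$.
\end{prior}

Throughout, $N\ge2$, and implied constants depend only on $n$ unless we indicate otherwise. Now attach to each line $L\subset\R^n$, in a measurable way, a Calder\'on--Zygmund kernel $K_L$ on $\R$ with
\begin{equation}\label{e:CZ}
\|\widehat{K_L}\|_\infty\le1,\qquad |K_L(t)|\le|t|^{-1},\qquad |K_L'(t)|\le|t|^{-2}.
\end{equation}
With $L=x+\R e_v$, define
\[
T_vf(x)=\int_\R K_L(t)f(x-te_v)\,dt,\qquad T_Vf=\max_{v\in V}|T_vf|.
\]

\begin{prior}[Karagulyan and Lacey \cite{KL}]
If $n=2$ and $\#V\le N$, then $\|T_V\|_{L^2\to L^2}\lesssim(\log N)^2$.
\end{prior}

The paper \cite{KL} ends by asking about higher dimensions. Its method shows that singular integrals cost only one more logarithm, so the difficulty lies with $M_V$. The critical exponent in $\R^n$ is $p=n$, and one expects $\|M_V\|_{L^n\to L^n}\lesssim_\varepsilon N^\varepsilon$. This would imply the Nikodym and Kakeya maximal conjectures, see the survey \cite{DPPs}. The sharp power of $N$ is known in several cases on $L^2$ \cite{DPPc,Kim,KP}, which is below the critical exponent when $n\ge3$.

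At the critical exponent one needs inequalities of the form
\begin{equation}\label{e:kak}
\int\Bigl(\sum_T\one_T\Bigr)^{\frac n{n-1}}\lesssim_\varepsilon\delta^{-\varepsilon}\sum_T|T|
\end{equation}
for families of $\delta$-tubes of unit length. For tubes with $\delta$-separated directions, \eqref{e:kak} is due to C\'ordoba \cite{Cor} when $n=2$. For $n=3$ it was recently proved in \cite{OAI}, after the solution of the Kakeya set conjecture by Wang and Zahl \cite{WZ}. For $n\ge4$ the published linear estimates, such as \cite{HRZ,KT,Wolff,Zahl}, do not reach the exponent $n/(n-1)$. The multilinear theorem \cite{BCT,Guth} reaches it under a transversality assumption.

Guth, Solomon and Wang studied a different hypothesis, in which the lines themselves are separated.

\begin{prior}[\cite{GSW}]\label{t:GSW}
Let $n=2$ or $3$, and $\delta\le\rho\le1$. Let $\mathbb T$ be a family of about $\rho^{-2(n-1)}$ $\delta$-tubes in the unit cube, with at most one in any $\rho$-tube. If $r>\max\{1,\delta^{n-1-\varepsilon}\#\mathbb T\}$, then the number of essentially disjoint $\delta$-balls that meet at least $r$ tubes is
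\[
\lesssim_\varepsilon\delta^{-\varepsilon}(\#\mathbb T)^{\frac n{n-1}}\,r^{-\frac{n+1}{n-1}}.
\]
\end{prior}

For $\rho=\sqrt\delta$ there are about $\delta^{-(n-1)}$ tubes, as in the Kakeya problem, and Theorem~\ref{t:GSW} gives \eqref{e:kak} for such families.

Our main result, Theorem~\ref{t:main}, proves \eqref{e:kak} for $\sqrt\delta$-separated lines \emph{in every dimension}, with $\log(1/\delta)$ in place of $\delta^{-\varepsilon}$. To our knowledge this is new for all $n\ge4$, even with the factor $\delta^{-\varepsilon}$. The theorem also gives the exponents of Theorem~\ref{t:GSW} in every dimension, provided that $r$ exceeds a constant and the rich points are suitably separated (Corollary~\ref{c:ST}). For directional operators it has the following consequence.

\begin{corollary}\label{c:dir}
Let $V$ be any set of at most $N$ slopes in the ball $\{|v|\le N^{-1/2}\}$. Then for all $f\in L^n(\R^n)$,
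\begin{align}
\Bigl(\int_{|\theta|\le1}\|M_{V+\theta}f\|_n^n\,d\theta\Bigr)^{1/n}&\lesssim(\log N)^{1+1/n}\|f\|_n,\label{e:dirM}\\
\Bigl(\int_{|\theta|\le1}\|T_{V+\theta}f\|_n^n\,d\theta\Bigr)^{1/n}&\lesssim(\log N)^{2+1/n}\|f\|_n.\label{e:dirT}
\end{align}
\end{corollary}

Any finite set of slopes can be moved into this ball by a linear map, without changing the norm of $M_V$. So \eqref{e:dirM} for a single value of $\theta$ would be the conjectured bound for arbitrary directions. We do not prove that bound, and we do not prove \eqref{e:kak} for tubes with separated directions.

The method is to make time complex. To each line we attach a Gaussian that depends holomorphically on a point $z$ of the upper half-plane, and we consider the Gram determinant of these Gaussians. At $z=i$ they are almost orthogonal, because the lines are separated. Near the real axis they record little more than the positions of the lines, so the determinant is very small when many tubes overlap. Subharmonicity prevents this from happening at too many times.

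Several older ideas stand behind this argument. The smallness of an interpolation determinant at clustered points is the basis of the method of Bombieri and Pila \cite{BP}. The count that produces the exponent $n/(n-1)$ is that of the method of multiplicities over finite fields \cite{DKSS,EOT}. Replacing the degree of a polynomial by an estimate for bounded analytic functions was suggested by Arsovski's proof of the $p$-adic Kakeya conjecture \cite{Ars}. Subharmonicity is used as in Herman's work \cite{Her}.

\section{Separated Tubes}

We identify the line $t\mapsto(t,a+tv)$ with the point $\ell=(a,v)\in\R^d\times\R^d$, and write $\ell(t)=a+tv$. The space
\[
\LL=\{(a,v)\in\R^d\times\R^d:\ |v|\le2\}
\]
carries the Euclidean distance and Lebesgue measure of $\R^{2d}$. The $\delta$-tube around $\ell$ is
\[
T_\ell=\{(t,x)\in[0,1]\times\R^d:\ |x-\ell(t)|\le\delta\},\qquad |T_\ell|\approx\delta^d.
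\]

\begin{theorem}\label{t:main}
There is a constant $C_0=C_0(n)$ with the following property. Let $\rho>0$ and $\rho^2\le\delta\le1/2$. Let $\cL\subset\LL$ be a finite $\rho$-separated set, and put $G=\sum_{\ell\in\cL}\one_{T_\ell}$. Then
\begin{equation}\label{e:main1}
\int_{\{G\ge C_0(\delta/\rho^2)^d\}}G^{\frac n{n-1}}\lesssim\log\frac1\delta\cdot\delta^d\,\#\cL.
\end{equation}
In particular, if $\cL$ is $\sqrt\delta$-separated, then
\begin{equation}\label{e:main2}
\int G^{\frac n{n-1}}\lesssim\log\frac1\delta\cdot\delta^d\,\#\cL.
\end{equation}
\end{theorem}

The threshold $(\delta/\rho^2)^d$ is the order of the average of $G$ for a maximal $\rho$-separated family in the unit ball of $\LL$. Inequality \eqref{e:main2} follows from \eqref{e:main1} because $\int G\approx\delta^d\#\cL$ controls the set where $G<C_0$.

Letting the thickness depend on the multiplicity turns \eqref{e:main1} into an incidence bound.

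\begin{corollary}\label{c:ST}
There are constants $c,r_0>0$, depending only on $n$, with the following property. Let $\cL\subset\LL$ be finite and $\rho$-separated, where $\rho\le1/2$. Let $r\ge r_0$ and $\sigma=c\rho^2r^{1/d}$. Let $P\subset[0,1]\times\R^d$ be $\sigma$-separated, and suppose that for each $(t,x)\in P$ at least $r$ lines $\ell\in\cL$ satisfy $|x-\ell(t)|\le\sigma$. Then
\begin{equation}\label{e:ST}
\#P\lesssim\log\frac1\rho\cdot\rho^{-2}\,\#\cL\cdot r^{-\frac{n+1}{n-1}}.
\end{equation}
\end{corollary}

If $\#\cL\approx\rho^{-2d}$, then $\rho^{-2}\#\cL\approx(\#\cL)^{n/(n-1)}$. The condition $\delta\le\sigma$ then reads $r\gtrsim\delta^{n-1}\#\cL$. So the exponents and the threshold agree with Theorem~\ref{t:GSW}. The main difference is that we count rich points at separation $\sigma$ rather than $\delta$.

\begin{proof}
For fixed $(t,x)$, at most $C(\sigma+\rho)^d\rho^{-2d}$ lines of $\cL$ satisfy $|x-\ell(t)|\le\sigma$. If $\sigma>1/8$, this number is $\lesssim c^dr$, so $P$ is empty when $c$ is small.

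Otherwise apply \eqref{e:main1} with $\delta=4\sigma$. Choose $c$ so small that $C_0(\delta/\rho^2)^d=C_0(4c)^dr\le r$, and then $r_0$ so large that $\delta\ge\rho^2$. The open balls of radius $\sigma/2$ about the points of $P$ are disjoint. At least half of each ball lies in $[0,1]\times\R^d$, and $G\ge r$ on that part. Hence
\[
\#P\cdot\sigma^nr^{1+1/d}\lesssim\log\frac1\rho\cdot\sigma^d\,\#\cL,
\]
which is \eqref{e:ST}.
\end{proof}

The dual form of \eqref{e:main2} is a maximal inequality. For $f$ on $[0,1]\times\R^d$, write $\langle f\rangle_T=|T|^{-1}\int_T|f|$ and
\[
\cX f(\ell)=\sup\bigl\{\langle f\rangle_{T_{\ell'}}:\ \ell'\in\LL,\ |\ell'-\ell|\le\sqrt\delta\bigr\},\qquad\ell\in\LL.
\]
The supremum runs over about $\delta^{-d}$ essentially different tubes, as many as in the Nikodym maximal function.

\begin{corollary}\label{c:X}
For $0<\delta\le1/2$,
\begin{align}
\|\cX f\|_{L^{n,\infty}(\LL)}&\lesssim\Bigl(\log\frac1\delta\Bigr)^{\frac{n-1}n}\|f\|_n,\label{e:Xweak}\\
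\|\cX f\|_{L^n(\LL)}&\lesssim\log\frac1\delta\cdot\|f\|_n.\label{e:Xstrong}
\end{align}
\end{corollary}

\begin{proof}
Put $\Lambda=\log(1/\delta)$. Let $\ell_1,\dots,\ell_m$ be $3\sqrt\delta$-separated points of $\{\cX f>\lambda\}$. Choose $\ell_i'$ within $\sqrt\delta$ of $\ell_i$ so that $\langle f\rangle_{T_{\ell_i'}}>\lambda$. The $\ell_i'$ are $\sqrt\delta$-separated, so H\"older's inequality and \eqref{e:main2} give
\[
\lambda m\delta^d\lesssim\int|f|\sum_i\one_{T_{\ell_i'}}\lesssim\|f\|_n\,(\Lambda m\delta^d)^{\frac{n-1}n}.
\]
Thus $m\delta^d\lesssim\Lambda^{n-1}\lambda^{-n}\|f\|_n^n$. If $m$ is maximal, the set $\{\cX f>\lambda\}$ is covered by $m$ balls of volume $\approx\delta^d$. This proves \eqref{e:Xweak}.

For \eqref{e:Xstrong} we use Str\"omberg's interpolation argument \cite{Str}. Every tube in the definition of $\cX f(\ell)$ lies in the $3\sqrt\delta$-tube around $\ell$. By Fubini's theorem, $\|\cX f\|_1\lesssim\delta^{-d/2}\|f\|_1$. Also $\|\cX f\|_\infty\le\|f\|_\infty$. Splitting $f$ at the heights $\lambda$ and $\lambda\delta^{-1/2}$, we get
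\[
|\{\cX f>3\lambda\}|\lesssim\frac{\Lambda^{n-1}}{\lambda^n}\int_{\lambda<|f|\le\lambda\delta^{-1/2}}|f|^n+\frac{\delta^{-d/2}}\lambda\int_{|f|>\lambda\delta^{-1/2}}|f|.
\]
Multiply by $\lambda^{n-1}$ and integrate in $\lambda$. The two terms contribute $O(\Lambda^n\|f\|_n^n)$ and $O(\|f\|_n^n)$.
\end{proof}

Next we consider vector fields. Put $f_s(t,x)=f(s+t,x)$. For a measurable field of slopes $u:\R^n\to\{|v|\le2\}$, define
\[
A_uf(s,a)=\langle f_s\rangle_{T_\ell},\qquad\ell=(a,u(s,a)).
\]
These operators linearize the Nikodym maximal function. The parameter $\beta$ below is a variant of the density of Lacey and Li \cite{LL}. It measures how often the field points along one $\sqrt\delta$-tube.

\begin{corollary}\label{c:field}
Let $0<\delta\le1/2$, and suppose that for all $s\in\R$ and $\ell\in\LL$,
\[
\bigl|\{a\in\R^d:\ |(a,u(s,a))-\ell|\le\sqrt\delta\}\bigr|\le\beta\delta^{d/2}.
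\]
Then $\|A_u\|_{L^n\to L^n}\lesssim(\beta\delta^{-d/2})^{1/n}\log(1/\delta)$.
\end{corollary}

For a field that is equidistributed at scale $\sqrt\delta$ we have $\beta\approx\delta^{d/2}$. The conjectured Nikodym bound therefore holds for all such fields.

\begin{proof}
We have $A_uf(s,a)\le\cX f_s(\ell)$ for all $\ell\in\LL$ within $\sqrt\delta$ of $(a,u(s,a))$. These $\ell$ form a set of measure $\approx\delta^d$. Raise the inequality to the power $n$, average over these $\ell$, and integrate in $a$. This gives
\[
\int A_uf(s,a)^n\,da\lesssim\beta\delta^{-d/2}\|\cX f_s\|_n^n.
\]
Now apply \eqref{e:Xstrong} and integrate in $s$.
\end{proof}

\begin{proof}[Proof of \eqref{e:dirM}]
The one-dimensional maximal theorem gives $\|M_{V+\theta}\|_{L^n\to L^n}\lesssim N$. So we may assume that $N\ge10$, and that $f\ge0$ is smooth with compact support. Choose $J\ge1$ with $2^J\le N/5<2^{J+1}$, and put $\delta=2^{-J}$.

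Fix a smooth $\phi\ge0$, supported in $[-2,2]$ and equal to one on $[-1,1]$, and let
\[
B_{v,k}f(x)=\int f(x+2^kte_v)\phi(t)\,dt,\qquad k\in\Z.
\]
Then $M_vf\lesssim\sup_kB_{v,k}f$. Let $S_j$ be the Fourier multiplier with symbol $\chi(2^{-j}\xi)$, where $\chi$ is smooth, equal to one for $|\xi|\le1$ and to zero for $|\xi|\ge2$. Put $\Delta_j=S_j-S_{j-1}$. For each $k$ we decompose
\[
f=S_{-k}f+g_k+\sum_{j>J}\Delta_{j-k}f,\qquad g_k=(S_{J-k}-S_{-k})f.
\]

\emph{Low frequencies.} For $|v|\le2$, the function $|B_{v,k}S_{-k}f|$ is bounded by a constant times the Hardy--Littlewood maximal function of $f$ on $\R^n$. So these terms contribute $O(\|f\|_n)$.

\emph{High frequencies.} For $|v|\le1$ and $\xi=(\xi_0,\xi')\ne0$,
\[
\int_{|\theta|\le1}|\widehat\phi(\xi\cdot e_{v+\theta})|^2\,d\theta\lesssim|\xi|^{-1}.
\]
If $|\xi'|\ge|\xi|/4$, this follows by integrating first in the direction of $\xi'$. Otherwise $|\xi\cdot e_{v+\theta}|\ge|\xi|/3$, and we use the decay of $\widehat\phi$. By Plancherel's theorem, the case $p=2$ of the following inequality holds:
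\[
\Bigl(\sum_k\int_{|\theta|\le1}\|B_{v+\theta,k}\Delta_{j-k}f\|_p^p\,d\theta\Bigr)^{1/p}\lesssim2^{-j/p}\|f\|_p.
\]
The case $p=\infty$ is clear, so it holds for $p=n$ by interpolation. Bound the supremum over $v\in V$ and $k$ by the $\ell^n$ sum. The high frequencies then contribute at most a constant times
\[
\sum_{j>J}(N2^{-j})^{1/n}\|f\|_n\lesssim\|f\|_n.
\]

\emph{Middle frequencies.} We claim that
\begin{equation}\label{e:mid}
\int_{|\theta|\le1}\Bigl\|\max_{v\in V}|B_{v+\theta,k}g_k|\Bigr\|_n^n\,d\theta\lesssim J^n\|g_k\|_n^n.
\end{equation}
By dilation it suffices to treat $k=0$. Let $g$ be the convolution of $|g_0|$ with $\delta^{-n}(1+|x|/\delta)^{-n-1}$. The spectrum of $g_0$ lies in $\{|\xi|\le2/\delta\}$, so $|g_0|\lesssim g$. Moreover $\|g\|_n\lesssim\|g_0\|_n$, and the values of $g$ at points within distance $\delta$ are comparable. Hence, for $i\in\{-2,-1,0,1\}$,
\[
\int_i^{i+1}|g_0(s+t,a+t(v+\theta))|\,dt\lesssim\langle g_{s+i}\rangle_{T_{\ell'}},\qquad\ell'=(a+i(v+\theta),v+\theta).
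\]
Here $g_{s+i}$ denotes the translate $g(s+i+t,x)$. The distance from $\ell'$ to $(a+i\theta,\theta)$ is at most $\sqrt5\,N^{-1/2}\le\sqrt\delta$. So the right side is at most $\cX g_{s+i}(a+i\theta,\theta)$, which does not depend on $v$. Integrate its $n$th power in $(a,\theta)$ using \eqref{e:Xstrong}, and then in $s$. This proves \eqref{e:mid}.

Finally $\sum_k\|g_k\|_n^n\lesssim J\|f\|_n^n$, by interpolation between $L^2$ and $L^\infty$. Summing \eqref{e:mid} over $k$ shows that the middle frequencies contribute $O(J^{1+1/n}\|f\|_n)$.
\end{proof}

\begin{proof}[Proof of \eqref{e:dirT}]
We compare singular integrals with averages as in \cite{DDP,KL}. Let $K$ satisfy \eqref{e:CZ}, let $T^*$ be its maximal truncation, and let $M$ be the maximal function on $\R$. It is classical that $T^*$ is bounded on $L^n(\R)$ and that $|K*g|\lesssim T^*g+|g|$. The exponential good-$\lambda$ inequality \cite{Buc,Hunt} states that
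\[
|\{T^*g>2\lambda,\ Mg\le\gamma\lambda\}|\le Ce^{-c/\gamma}|\{T^*g>\lambda\}|,\qquad\lambda,\gamma>0,
\]
with absolute constants $C,c>0$. Apply it on every line with $\gamma=c/\log N$. Writing $T_v^*$ for the maximal truncation of $T_v$, we get
\[
\Bigl|\Bigl\{\max_{v\in V+\theta}T_v^*f>2\lambda\Bigr\}\Bigr|\le|\{M_{V+\theta}f>\gamma\lambda\}|+\frac CN\sum_{v\in V+\theta}|\{T_v^*f>\lambda\}|.
\]
Therefore $\|T_{V+\theta}f\|_n\lesssim\log N\,\|M_{V+\theta}f\|_n+\|f\|_n$, and \eqref{e:dirM} applies.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

We use two classical facts about positive semidefinite matrices. The determinant is at most the product of the diagonal entries (Hadamard). More generally, for any partition of the index set, it is at most the product of the determinants of the diagonal blocks (Fischer). For $\alpha,\alpha'\in\C^d$ we write $\alpha\cdot\alpha'=\sum_j\alpha_j\alpha_j'$ and $|\alpha|^2=\alpha\cdot\bar\alpha$.

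Put $m=\#\cL$ and $h=\kappa\rho^2$, where $\kappa=\kappa(n)\in(0,1]$ is chosen below. For $\ell=(a,v)$ and $z=s+iy$ with $y>0$, define $\psi_\ell(z)\in L^2(\R^d)$ by
\[
\psi_\ell(z)(\xi)=\exp\Bigl(\frac{iz}{2h}|\xi-v|^2-\frac ih\,\xi\cdot a\Bigr).
\]
The map $z\mapsto\psi_\ell(z)$ is holomorphic from the upper half-plane to $L^2(\R^d)$. Since $|\psi_\ell(z)(\xi)|^2=e^{-y|\xi-v|^2/h}$, the norm
\begin{equation}\label{e:norm}
\|\psi_\ell(z)\|_2^2=(\pi h/y)^{d/2}
\end{equation}
does not depend on the line. Let $\Gamma(z)$ be the normalized Gram matrix,
\[
\Gamma_{\ell\ell'}(z)=(\pi h/y)^{-d/2}\langle\psi_\ell(z),\psi_{\ell'}(z)\rangle,\qquad\ell,\ell'\in\cL,
\]
and put
\[
U(z)=-\log\det\Gamma(z).
\]
By Hadamard's inequality, $0\le U\le\infty$.

The first lemma shows that, up to unimodular factors, $\Gamma(z)$ depends only on the complex positions $\ell(z)=a+zv$.

\begin{lemma}\label{l:gram}
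Fix $z=s+iy$ with $y>0$, and fix $x\in\R^d$. Put $\alpha_\ell=(\ell(z)-x)/\sqrt{2hy}\in\C^d$. There are numbers $\epsilon_\ell$ of modulus one such that
\begin{equation}\label{e:gram}
\Gamma_{\ell\ell'}(z)=\epsilon_\ell\,\overline{\epsilon_{\ell'}}\,\exp\Bigl(\alpha_\ell\cdot\overline{\alpha_{\ell'}}-\tfrac12|\alpha_\ell|^2-\tfrac12|\alpha_{\ell'}|^2\Bigr).
\end{equation}
In particular,
\begin{equation}\label{e:mod}
|\Gamma_{\ell\ell'}(z)|=\exp\Bigl(-\frac{|\ell(z)-\ell'(z)|^2}{4hy}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $w_\ell=\ell(z)-x$ and $c_\ell=e^{iz|v|^2/2h}$. Expanding $|\xi-v|^2$ gives
\[
\psi_\ell(z)(\xi)=c_\ell\,\exp\Bigl(\frac{iz}{2h}|\xi|^2-\frac ih\,\xi\cdot x\Bigr)\,e^{-i\xi\cdot w_\ell/h}.
\]
The middle factor is the same for all lines, and its squared modulus is $e^{-y|\xi|^2/h}$. Evaluating the Gaussian integral, we get
\[
\Gamma_{\ell\ell'}(z)=c_\ell\,\overline{c_{\ell'}}\,\exp\Bigl(-\frac{(w_\ell-\overline{w_{\ell'}})\cdot(w_\ell-\overline{w_{\ell'}})}{4hy}\Bigr)=b_\ell\,\overline{b_{\ell'}}\,\exp(\alpha_\ell\cdot\overline{\alpha_{\ell'}}),
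\]
where $b_\ell=c_\ell\exp(-w_\ell\cdot w_\ell/4hy)$. Since $\Gamma_{\ell\ell}=1$, we have $|b_\ell|=e^{-|\alpha_\ell|^2/2}$. This proves \eqref{e:gram}. The real part of the exponent in \eqref{e:gram} is $-|\alpha_\ell-\alpha_{\ell'}|^2/2$, which gives \eqref{e:mod}.
\end{proof}

The separation of the lines is used only in the next lemma.

\begin{lemma}\label{l:mean}
If $\kappa$ is small enough, then
\[
\int_0^1U(s+i\delta)\,ds\lesssim m\log\frac1\delta.
\]
\end{lemma}

\begin{proof}
At $z=i$ we have $|\ell(i)-\ell'(i)|=|\ell-\ell'|$. At most $(2j+3)^{2d}$ lines of $\cL$ lie within distance $(j+1)\rho$ of a given one. So by \eqref{e:mod},
\[
\sum_{\ell'\ne\ell}|\Gamma_{\ell\ell'}(i)|\le\sum_{j\ge1}(2j+3)^{2d}e^{-j^2/4\kappa}\le\frac12
\]
when $\kappa$ is small. All eigenvalues of $\Gamma(i)$ are then at least $1/2$, and
\begin{equation}\label{e:deep}
U(i)\le m\log2.
\end{equation}

Enumerate $\cL=\{\ell_1,\dots,\ell_m\}$, and put
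\[
F(z)=\log\det\bigl(\langle\psi_{\ell_j}(z),\psi_{\ell_k}(z)\rangle\bigr)_{j,k}=\log\|\psi_{\ell_1}(z)\wedge\dots\wedge\psi_{\ell_m}(z)\|^2.
\]
The exterior product is a holomorphic function of $z$ with values in a Hilbert space, and it does not vanish at $z=i$. Hence $F$ is subharmonic in the upper half-plane. By \eqref{e:norm},
\begin{equation}\label{e:FU}
F(z)=\frac{md}2\log\frac{\pi h}y-U(z).
\end{equation}
In particular $F$ is bounded above in the closed half-plane $\{y\ge\delta\}$. So it is majorized there by its Poisson integral:
\[
F(i)\le\int_\R F(s+i\delta)\,\omega(s)\,ds,\qquad\omega(s)=\frac1\pi\,\frac{1-\delta}{s^2+(1-\delta)^2}.
\]
Since $\int\omega=1$, inserting \eqref{e:FU} gives
\[
\int_\R U(s+i\delta)\,\omega(s)\,ds\le U(i)+\frac{md}2\log\frac1\delta.
\]
Now use \eqref{e:deep}, together with $U\ge0$ and $\omega\ge1/(4\pi)$ on $[0,1]$.
\end{proof}

The last lemma says that a crowded Gram matrix has a very small determinant. The exponent $1+1/d=n/(n-1)$ enters here.

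\begin{lemma}\label{l:crowd}
Let $B\ge1$ and $\mu\ge2(9B)^d$. Let $\alpha_1,\dots,\alpha_\mu\in\C^d$ satisfy $|\alpha_j|^2\le B$. Then the matrix
\[
H_{jl}=\exp\Bigl(\alpha_j\cdot\overline{\alpha_l}-\tfrac12|\alpha_j|^2-\tfrac12|\alpha_l|^2\Bigr),\qquad1\le j,l\le\mu,
\]
satisfies $\det H\le\exp(-\mu^{1+1/d}/9)$.
\end{lemma}

\begin{proof}
Let $k=\lfloor(\mu/2)^{1/d}\rfloor$. Then
\[
k^d\le\mu/2,\qquad k\ge8B\ge e^2B,\qquad k\ge\tfrac49\mu^{1/d}.
\]
The matrix $H$ is the Gram matrix of the unit vectors
\[
\Bigl(e^{-|\alpha_j|^2/2}\,\frac{\alpha_j^\nu}{\sqrt{\nu!}}\Bigr)_\nu,\qquad1\le j\le\mu,
\]
where $\nu$ runs over all multi-indices. Write $H=H'+H''$, where $H'$ collects the terms with $|\nu|<k$. Both matrices are positive semidefinite. The rank of $H'$ is at most $k^d\le\mu/2$, and
\[
H''_{jj}=e^{-|\alpha_j|^2}\sum_{i\ge k}\frac{|\alpha_j|^{2i}}{i!}\le\frac{B^k}{k!}\le\Bigl(\frac{eB}k\Bigr)^k\le e^{-k}.
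\]

Let $q=\lceil\mu/2\rceil$. Choose an orthonormal basis of $\C^\mu$ whose first $q$ vectors lie in the kernel of $H'$. In this basis, the first $q$ diagonal entries of $H$ have sum at most $\operatorname{tr}H''\le\mu e^{-k}$. The others have sum at most $\operatorname{tr}H=\mu$. By Hadamard's inequality and the inequality between the arithmetic and geometric means,
\[
\det H\le\Bigl(\frac{\mu e^{-k}}q\Bigr)^q\Bigl(\frac\mu{\mu-q}\Bigr)^{\mu-q}\le2^\mu e^{-k\mu/2}\le e^{-k\mu/4}.
\]
The last step uses $k\ge8$. Since $k/4\ge\mu^{1/d}/9$, the lemma follows.
\end{proof}

\begin{proof}[Proof of \eqref{e:main1}]
Fix $s\in[0,1]$ and let $z=s+i\delta$. Tile $\R^d$ by half-open cubes $Q$ of side $\delta$, with centers $x_Q$. Put
\[
\cL_Q=\{\ell\in\cL:\ \ell(s)\in Q\},\qquad\mu_Q=\#\cL_Q.
\]
For $\ell\in\cL_Q$ we have
\[
|\ell(z)-x_Q|^2=|\ell(s)-x_Q|^2+\delta^2|v|^2\le(d+4)\delta^2.
\]
Apply Lemma~\ref{l:gram} with $x=x_Q$. It shows that the diagonal block of $\Gamma(z)$ indexed by $\cL_Q$ is unitarily equivalent to a matrix $H$ of the form in Lemma~\ref{l:crowd}, with
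\[
B=\frac{(d+4)\delta^2}{2h\delta}=\frac{d+4}{2\kappa}\cdot\frac\delta{\rho^2}\ge1.
\]
Call $Q$ \emph{rich} if $\mu_Q\ge2(9B)^d$. Every diagonal block has determinant at most one. So Fischer's inequality and Lemma~\ref{l:crowd} give
\begin{equation}\label{e:lower}
U(s+i\delta)\ge\frac19\sum_{Q\text{ rich}}\mu_Q^{1+1/d}.
\end{equation}

If $(s,x)\in T_\ell$, then $\ell(s)$ lies in the cube containing $x$ or in a neighboring cube. Hence $G(s,x)\le3^d\mu_Q$ for one of these $3^d$ cubes $Q$. Define $C_0$ by
\[
C_0(\delta/\rho^2)^d=2\cdot3^d(9B)^d.
\]
It depends only on $n$. If $G(s,x)\ge C_0(\delta/\rho^2)^d$, then the cube $Q$ just found is rich. Therefore, by \eqref{e:lower},
\[
\int_{\{x:\ G(s,x)\ge C_0(\delta/\rho^2)^d\}}G(s,x)^{1+1/d}\,dx\lesssim\delta^d\sum_{Q\text{ rich}}\mu_Q^{1+1/d}\lesssim\delta^d\,U(s+i\delta).
\]
Integrate over $s\in[0,1]$ and apply Lemma~\ref{l:mean}.
\end{proof}

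\section{Extensions}

Apart from the logarithm, \eqref{e:main1} and \eqref{e:ST} are sharp in every dimension. This is shown by the usual grid example. Let $\rho=1/W$ for a large integer $W$, and let $\cL$ consist of all $(a,v)\in W^{-1}\Z^{2d}$ with $|a|,|v|\le1$. Let $Q\ge2$ be much smaller than $W$. Take the points
\[
(j/q,\,x),\qquad Q\le q\le2Q,\quad0<j<q,\quad\gcd(j,q)=1,\quad x\in(qW)^{-1}\Z^d,\quad|x|\le\tfrac12.
\]
There are about $Q^2(QW)^d$ of them, and their mutual distances are $\gtrsim1/(QW)$. A slope $v\in W^{-1}\Z^d$ with $|v|\le1/2$ gives a line of $\cL$ through $(j/q,x)$ whenever $jWv\equiv qWx$ modulo $q$. So each point lies on at least $r\approx(W/Q)^d$ lines. We have
\[
\frac1{QW}\approx\rho^2r^{1/d},\qquad Q^2(QW)^d\approx\rho^{-2}\,\#\cL\cdot r^{-\frac{n+1}{n-1}},
\]
which matches \eqref{e:ST}. For the same $\cL$, the average of $G$ is about $(\delta/\rho^2)^d$. Thus the separation $\sqrt\delta$ in \eqref{e:main2} cannot be replaced by $\delta^{1/2+\varepsilon}$.

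We do not know whether the logarithm is needed. The separation of the points in Corollary~\ref{c:ST} may also be unnecessary.

\begin{question}
Does Theorem~\ref{t:GSW} hold as stated for $n\ge4$?
\end{question}

Our proof does not extend as it stands to tubes with $\delta$-separated directions. Such a family can have $\delta^{-d/2}$ lines in one ball of radius $\sqrt\delta$ in $\LL$, and then \eqref{e:deep} fails. The same obstacle limits the size of the cap in Corollary~\ref{c:dir}. The conjectured bound for arbitrary directions would allow a cap of radius one, with a loss of $N^\varepsilon$.

\begin{question}
For $n\ge4$, does Corollary~\ref{c:dir} hold, with some power of $\log N$, for caps of radius $N^{-\gamma}$ with $\gamma<1/2$?
\end{question}

\end{document}
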